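\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\fib}{fib}

\title[A non-regular filling in the standard ball]{A non-regular exact Lagrangian filling in the standard symplectic ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Legendrian knot in the standard contact three-sphere, together with an exact Lagrangian filling of genus two in the standard symplectic four-ball, which is not regular in the sense of Eliashberg, Ganatra and Lazarev. Spinning gives non-regular fillings in the standard balls of all higher dimensions. We also find a filling of a Legendrian link which is not even smoothly isotopic to a regular one. The obstruction is a failure of the telescope conjecture for the partially wrapped Fukaya category of the boundary.
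\end{abstract}

\maketitle

\section{Introduction}

An exact Lagrangian filling $L$ of a Legendrian submanifold $\Lambda$ induces an augmentation of the Chekanov--Eliashberg algebra of $\Lambda$. By Seidel's isomorphism, outlined by Ekholm in \cite{Ek} and proved by Dimitroglou Rizell in \cite{DR}, the linearised Legendrian contact cohomology of this augmentation is the singular homology of $L$. The algebra of the boundary thus controls the topology of every filling. It is natural to ask whether every filling can also be built from standard pieces.

For Legendrian links in the three-sphere, the usual construction concatenates traces of Legendrian isotopies, saddles and standard discs \cite{EHK}. The resulting fillings are called \emph{decomposable}. Eliashberg, Ganatra and Lazarev \cite{EGL} introduced a more general class, which makes sense in all dimensions. A filling is \emph{regular} if it becomes tangent to the Liouville vector field after a deformation of the ambient Weinstein structure. Decomposable fillings are regular by work of Conway, Etnyre and Tosun \cite{CET}. The regular fillings are those that can be described by Weinstein handle diagrams; see \cite{BRW} for their relation to Lefschetz fibrations.

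It was asked in \cite[Problem 2.5]{EGL} whether all exact Lagrangians in Weinstein domains are regular, and for fillings a positive answer has been expected \cite[Section 1.2]{DRG}. The basic case is that of the standard ball.

Non-regular cobordisms with a non-empty negative end are known. These include the caps of Eliashberg--Murphy \cite{EM} and Lin \cite{Lin}, and the concordances of Dimitroglou Rizell--Golovko \cite{DRG}. See also \cite{Cas,Gol,Gua} for recent work on decomposability of concordances. In \cite{EM,Lin,DRG} regularity is excluded by smooth topology: the cobordism must have a local maximum. This cannot happen for an orientable filling in the four-ball, which is always smoothly ribbon \cite{BO}.

In this paper we show that the standard ball of every dimension at least four contains a non-regular filling. To our knowledge, none was known in any dimension.

\section{Results}

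We write $B^{2n}$ for the ball with its standard Weinstein structure, and $S^{2n-1}$ for its contact boundary. All fillings are exact and embedded.

\subsection{Non-regular fillings}

\begin{theorem}\label{thm:main}
There is a Legendrian knot $\Lambda\subset S^3$ with an orientable exact Lagrangian filling $L\subset B^4$, of genus two and vanishing Maslov class, which is not regular. For every $n\geq 3$ there is a non-regular exact Lagrangian filling in $B^{2n}$ which has vanishing Maslov class and is diffeomorphic to $L\times S^{n-2}$.
\end{theorem}

A generic filling misses a closed ray from the origin. We can therefore regard these examples as fillings inside the symplectisation of the standard contact $\R^{2n-1}$, which is the setting of \cite{DR,EHK}. Regularity is invariant under Hamiltonian isotopy, so \cite{CET} gives the following.

\begin{corollary}
The filling $L\subset\R\times\R^3$ is not Hamiltonian isotopic to a decomposable filling.
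\end{corollary}

For links, we can exclude all regular fillings of a given topological type.

\begin{theorem}\label{thm:link}
There is a Legendrian link in $S^3$, partitioned into sublinks $\Lambda_1,\dots,\Lambda_m$, with the following properties.
\begin{enumerate}
\item The sublinks $\Lambda_j$ bound pairwise disjoint exact Lagrangian fillings in $B^4$.
\item No filling $L_1\sqcup\dots\sqcup L_m\subset B^4$ with $\partial L_j=\Lambda_j$ is regular.
\end{enumerate}
In particular, the filling in \textup{(1)} is not smoothly isotopic, relative to its boundary, to a regular filling.
\end{theorem}

Both theorems are proved in Section~\ref{sec:proofs}.

\subsection{The obstruction}

Modules over the partially wrapped Fukaya category of $(B^{2n},\Lambda)$ are sheaves with microsupport in $\Lambda$ \cite{GPS3}. A filling $L$ defines such a sheaf $Y_L$, and in this language Seidel's isomorphism reads $\Ext^*(Y_L,Y_L)\cong H^*(L)$. Thus local systems on $L$ account for all \emph{formal} deformations of $Y_L$.

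Regularity implies more. The local systems on a regular filling are cut out by the vanishing of Floer homology with finitely many Lagrangian discs, which is a \emph{Zariski open} condition.

Our knot has a family of sheaves governed by the equation
\begin{equation}\label{eq:main}
x=t\,x^2\,t^{-1},
\end{equation}
in which $Y_L$ is the solution $x=0$, $t=1$. Every formal deformation of this solution has $x=0$. However, there is a solution with $x\neq0$, over a skew field, which satisfies every open condition that $Y_L$ satisfies.

Three earlier ideas enter the proof. The algebraic mechanism is a finitely presented variant of Keller's counterexample to the generalised smashing, or telescope, conjecture \cite{Kel}. The passage from a constructible sheaf to a Lagrangian is modelled on the standard branes of Nadler and Zaslow \cite{NZ}. The product in \eqref{eq:main} comes from the rule by which two crossing Stokes lines emit a third \cite{BNR,GMN}. What is new here is a line that is emitted by its own self-crossing, and the fact that an embedded exact Lagrangian can carry it.

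\begin{remark}
We do not claim that the knot in Theorem~\ref{thm:main} has no other filling which is regular. The argument also uses the fundamental group of $L$, and it leaves open whether all Lagrangian discs in $B^4$ are regular.
\end{remark}

\section{General definitions}

All coefficients are in $k=\Z/2$. A \emph{sheaf} is an object of the unbounded derived category of sheaves of $k$-vector spaces, and $\Loc(L)$ is the category of locally constant sheaves on $L$.

\subsection{Regular fillings}\label{sec:regular}

We use the same notation for a Weinstein domain $X$ and its completion. A \emph{filling} of a closed Legendrian $\Lambda\subset\partial X$ is a properly embedded exact Lagrangian which, outside a compact set, is the cylinder over $\Lambda$.

A filling $L$ is \emph{regular} if the Weinstein structure is homotopic to one whose Liouville vector field is tangent to $L$, through structures for which $L$ remains an exact Lagrangian with Legendrian boundary. By \cite[Lemma 2.2]{EGL}, the final structure can then be chosen so that $X$ is obtained from the standard Weinstein neighbourhood of $L$ by attaching Weinstein handles away from $\partial L$. By Moser's argument, the two completions are related by an exact symplectomorphism which is cylindrical at infinity and preserves $L$.

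If $Q$ is the interior of a compact manifold with boundary, we write $X_Q$ for the Weinstein domain obtained by rounding the corners of its disc cotangent bundle. The boundary of $X_Q$ contains the Legendrian $\partial Q$, and the complement of a neighbourhood of $\partial Q$ is the cosphere bundle $S^*Q$. The standard neighbourhood of a filling $L$ is $X_L$, and $X_{\R^n}=B^{2n}$.

\subsection{Sheaves and fronts}

For a closed Legendrian $\Lambda\subset S^*Q$, let $\Sh(Q,\Lambda)$ be the category of sheaves on $Q$ which vanish near $\partial Q$, and whose microsupport at infinity is contained in $\Lambda$ \cite{KS}. Such a sheaf $G$ is locally constant on the \emph{faces}, that is, the components of the complement of the front.

Across a smooth piece of the front there is a natural map $G_p\to G_{p'}$ between nearby stalks, where $p$ lies on the side into which the coorientation points. Its fibre is the \emph{microstalk}. Up to shift, the microstalk is locally constant along $\Lambda$.

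\subsection{Half-open domains}\label{sec:domains}

Let $P$ be a compact region in an open surface $P^+$. Suppose that $\partial P$ is smooth except for finitely many cusps, near which $P=\{s\geq 0,\ |z|\leq 2s^{3/2}\}$, and that $\partial P$ is continuously cooriented. We call an arc of $\partial P$ \emph{closed} if the coorientation points into $P$, and \emph{open} otherwise. The type changes exactly at the cusps.

Let $\Lambda_P\subset S^*P^+$ be the Legendrian lift of $\partial P$, and set
\[
C=P\cup\R_{>0}\cdot\Lambda_P\subset T^*P^+ .
\]
Let $F$ be the constant sheaf on the complement in $P$ of the open arcs and the cusps, extended by zero. Its microsupport is $C$; see \cite[Section 5.3]{KS}.

Conversely, a sheaf on $P^+$ which vanishes outside $P$, and whose microsupport at infinity lies in $\Lambda_P$, has the form $F\otimes\E$ with $\E\in\Loc(P)$. Indeed, the coorientation forces its stalks to vanish along the open arcs and at the cusps, and to agree with the interior stalks along the closed arcs.

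\section{Background on wrapped Fukaya categories}

Let $\W(X,\Lambda)$ be the wrapped Fukaya category of $X$ stopped at $\Lambda$, and let $\Mod(X,\Lambda)$ be its category of covariant modules. Every Lagrangian $K\in\W(X,\Lambda)$ defines a compact object of $\Mod(X,\Lambda)$, with $\Hom(K,G)=G(K)$.

These categories are $\Z$-graded unless we say otherwise. For Theorem~\ref{thm:link} we also use the \emph{ungraded} versions, which admit Lagrangians of arbitrary Maslov class. Their modules are obtained by replacing $k$ with $k[\theta^{\pm1}]$, where $|\theta|=1$.

\subsection{Structural results}

We use the following theorems of Ganatra, Pardon and Shende. All our fronts are generic, and may be assumed to be real analytic.

\begin{enumerate}
\item[(W1)] \emph{Comparison} \cite[Theorem 1.1]{GPS3}. The category $\Mod(T^*Q,\Lambda)$ is equivalent to the category of sheaves on $Q$ with microsupport at infinity in $\Lambda$, compatibly with restriction to open subsets. Evaluation on the cotangent fibre over a point of a face gives the stalk. Evaluation on a linking disc of $\Lambda$ gives the microstalk.
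\item[(W2)] \emph{Stop removal} \cite[Theorem 1.20]{GPS2}. For disjoint Legendrians $\Lambda$ and $\Gamma$, the category $\Mod(X,\Lambda)$ is the full subcategory of $\Mod(X,\Lambda\sqcup\Gamma)$ of modules that vanish on the linking discs of $\Gamma$.
\item[(W3)] \emph{Gluing} \cite[Theorem 1.28 and its corollaries]{GPS2}. Attaching subcritical handles to a Weinstein domain $X$, away from $\Lambda$, does not change $\Mod(X,\Lambda)$. Attaching critical handles along spheres $\Gamma$ disjoint from $\Lambda$ gives the category
\[
\Mod(X,\Lambda\sqcup\Gamma)\times_{\Loc(\Gamma)}\Loc(\text{core discs}),
\]
and the cocores are the images of the linking discs of $\Gamma$.
\end{enumerate}

The sector $T^*Q$ is $X_Q$ stopped at $\partial Q$, and the linking discs of this stop are cotangent fibres near $\partial Q$. Hence (W1) and (W2) give identifications
\begin{equation}\label{eq:ident}
\Mod(X_Q,\Lambda)=\Sh(Q,\Lambda),\qquad \Mod(X_L,\partial L)=\Loc(L).
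\end{equation}

\begin{lemma}\label{lem:handles}
Let $X$ be obtained from a Weinstein domain $X_0$ by attaching Weinstein handles away from $\Lambda$. Then $\Mod(X_0,\Lambda)$ is equivalent to the full subcategory of $\Mod(X,\Lambda)$ of modules that vanish on the cocores of the new critical handles. The equivalence preserves evaluation on the linking discs of $\Lambda$.
\end{lemma}

\begin{proof}
Attach the subcritical handles first, obtaining $X_1$, and then all the critical ones along a link $\Gamma$. By (W3), the modules in question are the objects of $\Mod(X_1,\Lambda\sqcup\Gamma)$ that vanish on the linking discs of $\Gamma$. By (W2) and (W3), these form the category $\Mod(X_1,\Lambda)=\Mod(X_0,\Lambda)$.
\end{proof}

\subsection{The module of a filling}

Let $L$ be a filling of $\Lambda$, and let $L^\epsilon$ be obtained by pushing its end a distance $\epsilon>0$ along the negative Reeb flow. For small $\epsilon$ these are isomorphic objects of $\W(X,\Lambda)$. We write $Y_L=\hom(L^\epsilon,-)$ for the corresponding module.

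As $\epsilon\to0$, the end of $L^\epsilon$ moves positively into the stop, so this wrapping is cofinal \cite[Lemma 2.2]{GPS2}. Thus $Y_L(K)$ is the unwrapped Floer complex $CF(L^\epsilon,K)$ for all sufficiently small $\epsilon$. In particular:
\begin{enumerate}
\item[(Y1)] $Y_L(K)=0$ if $K$ is disjoint from $L$.
\item[(Y2)] $Y_L$ has rank one on each linking disc of $\Lambda$, since such a disc meets $L$ once.
\item[(Y3)] $\Ext^*(Y_L,Y_L)=H^*Y_L(L^\epsilon)\cong H^*(L)$.
\end{enumerate}

\subsection{A consequence of regularity}

For a set $\Delta$ of objects, let $\Delta^\perp$ be the full subcategory of all $G$ such that $\Hom(K,G)=0$ for every $K\in\Delta$.

\begin{proposition}\label{prop:regular}
Let $L\subset B^{2n}$ be a regular filling of $\Lambda$ with vanishing Maslov class. There is a finite set $\Delta$ of compact objects of $\Mod(B^{2n},\Lambda)$ such that
\begin{enumerate}
\item $Y_L\in\Delta^\perp$, and
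\item $\Delta^\perp\simeq\Loc(L)$, by an equivalence which takes evaluation on the linking disc at a point of $\Lambda=\partial L$ to the stalk at that point, up to shift.
\end{enumerate}
For the ungraded categories, this holds with no assumption on the Maslov class.
\end{proposition}

\begin{proof}
Present the ball as $X_L$ with handles attached, as in Section~\ref{sec:regular}, and let $\Delta$ consist of the cocores of the critical handles. These are disjoint from $L$, so (1) follows from (Y1). Part (2) follows from Lemma~\ref{lem:handles} and \eqref{eq:ident}. The vanishing of the Maslov class ensures that the grading of the ball restricts to the standard grading of $X_L$.
\end{proof}

\section{Construction of the filling}

We construct a half-open domain $P$, an immersion $\pi\colon P^+\to\R^2$, and a function $f$ on $P^+$. The filling will be a smoothing of the image of $C+df$ in $T^*\R^2$.

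\subsection{The immersed domain}\label{sec:P}

Let $\gamma$ be the following oriented figure-eight curve in the $(q_1,q_2)$-plane. It leaves the origin eastwards, and turns left around a large lobe in the first quadrant. It then passes southwards through the origin, turns right around a large lobe in the third quadrant, and returns to the origin from the west. Inside the square $\Sigma=[-4,4]^2$ it consists of the two coordinate axes. We call its two arcs outside $\Sigma$ the \emph{upper} and the \emph{lower loop}.

Let $u\in\R/\ell\Z$ be arc length along $\gamma$, and let $v$ be the signed distance to the left of $\gamma$. On the horizontal passage through $\Sigma$ we have $du=dq_1$ and $v=q_2$. On the vertical passage we have $du=-dq_2$ and $v=q_1$.

Consider the annulus and the rectangle
\[
S=\R/\ell\Z\times[-1,1],\qquad T=[3,\ell-1]\times[-3,3],
\]
both immersed in the plane by the coordinates $(u,v)$. The initial end of $T$ lies on the line $q_1=3$, and we glue it to the left edge of the vertical passage of $T$. The terminal end of $T$ lies on the line $q_1=-1$, and we glue it to the right edge of the vertical passage of $S$.

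The resulting immersed surface has three sheets over $\Sigma$, with images
\begin{align*}
P^1&=\{|q_2|\leq1\},\\
P^2&=\{|q_1|\leq1\}\cup\{q_1\leq0,\ |q_2|\leq3\},\\
P^3&=\{|q_1|\leq3\}\cup\{q_1\geq0,\ |q_2|\leq3\}.
\end{align*}
Outside $\Sigma$ it consists of the narrow band $S$ running along the middle of the wide band $T$. On the four sides of $\Sigma$, these bands belong to the following sheets.
\begin{equation}\label{eq:table}
\begin{array}{c|cccc}
 &\text{east}&\text{north}&\text{south}&\text{west}\\ \hline
S&1&2&2&1\\
T&3&3&3&2
\end{array}
\end{equation}
This surface is a pair of pants. Its boundary components are the left edge of $S$, the left edge of $T$ around the upper lobe, and the union of all the remaining edges.

To make the boundary connected, we attach one thin \emph{handle} halfway along each loop. The handle starts on the left edge of $S$, and runs in the positive $v$-direction until it has passed the left edge of $T$. It then makes a U-turn and ends on that edge of $T$. Each handle joins two different boundary components. After slightly rounding the corners, we obtain a surface of genus two with connected boundary.

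The boundary of $T$ is crossed by a band in three places. The western arm of $P^2$ crosses the edge $q_1=-3$ of $P^3$, and each handle crosses the left edge of $T$. On both sides of each of these three crossings we pull out a small cusp from the edge of $T$, outside $\Sigma$ and away from all other sheets. We declare the three arcs between these pairs of cusps to be open, and the rest of the boundary to be closed.

This defines $P$ and $\pi$. The self-crossings of $\pi(\partial P)$ are transverse, so $\Lambda_P$ maps to an embedded Legendrian knot
\[
\Lambda\subset S^*\R^2\subset S^3 .
\]

\subsection{The overlap}\label{sec:overlap}

Suppose that two distinct points of $P$ have the same image. We call one of them the \emph{source} and the other the \emph{target}. Over $\Sigma$, the source is the point on the sheet with the smaller number. Over the loops, the target is the point on $T$. These rules agree by \eqref{eq:table}.

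Let $O$ be the set of all such pairs. Over $\Sigma$ it has the three pieces
\begin{align*}
O^{13}&=\{q_1\geq-3,\ |q_2|\leq1\},\\
O^{23}&=\{|q_1|\leq1\}\cup\{-3\leq q_1\leq0,\ |q_2|\leq3\},\\
O^{12}&=\{q_1\leq1,\ |q_2|\leq1\}.
\end{align*}
The upper loop joins $O^{13}$ to $O^{23}$, and the lower loop joins $O^{23}$ to $O^{12}$. Hence $O$ is connected. In the coordinates $(u,v)$, it is the strip $[-3,\ell+1]\times[-1,1]$ with three rectangular bumps. One bump lies on the right, in $O^{23}$. The other two lie on the left, at the handles.

Every arc of $\partial O$ comes from a closed arc of the source or from an open arc of the target, with one exception. The terminal segment $u=\ell+1$ comes from a closed arc of the target.

Let $Q\subset\R^2$ be a thin open neighbourhood of $\pi(P)$. It is a disc with four holes.

\begin{lemma}\label{lem:cover}
There is a finite regular covering $Q'\to Q$ such that each component of $P\times_QQ'$ is mapped injectively to $Q'$. The same holds for the universal covering of $Q$.
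\end{lemma}

\begin{proof}
The domain $Q$ retracts onto a wedge of four circles, given by the two loops and the two handles. The surface $P$ retracts onto a graph whose vertices $1,2,3$ lie over the origin. By \eqref{eq:table}, the edges over the upper loop are $1\to2$ and $3\to3$. The edges over the lower loop are $2\to1$ and $3\to2$. After sliding each handle to the beginning of its loop, we have one further edge over each of the other two circles.

Over each circle, the edges therefore form a partial bijection of $\{1,2,3\}$. Extend these to permutations. This defines a threefold covering $Q_3\to Q$, and a lift $P\to Q_3$ which separates the three vertices. The set of pairs in $O$ that are separated by this lift is open and closed. Since $O$ is connected, the lift is injective.

Now take any regular covering $Q'\to Q$ that factors through $Q_3$. The components of $P\times_QQ'$ are deck translates of components of the preimage of $P\subset Q_3$, and so they are embedded.
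\end{proof}

\subsection{The function}

\begin{lemma}\label{lem:f}
There is a smooth function $f$ on $P^+$ such that the map $T^*P^+\to T^*\R^2$ induced by $\pi$ is injective on the fibrewise translate $C+df$.
\end{lemma}

\begin{proof}
Given $f$, define $h\colon O\to\R$ by $h=f(\text{source})-f(\text{target})$. We need
\begin{equation}\label{eq:noncrit}
dh\notin C_{\mathrm{target}}-C_{\mathrm{source}}
\end{equation}
at each point of $O$.

In the interior of $O$ the right-hand side is $\{0\}$. Along $\partial O$ it is spanned by the outward conormal of $O$, except on the terminal segment, where it is spanned by the inward conormal $-du$. At a corner it is the sum of the two adjacent rays.

Consequently, a forbidden covector can have a positive $du$-component only on the boundary of a bump. On the right-hand bump its $dv$-component is then non-positive, and on the left-hand bumps it is non-negative. So \eqref{eq:noncrit} holds provided that
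\begin{equation}\label{eq:signs}
\begin{gathered}
\partial_uh>0\ \text{ on } O,\\
\partial_vh>0\ \text{ on the right-hand bump},\qquad
\partial_vh<0\ \text{ on the left-hand bumps}.
\end{gathered}
\end{equation}

On the three sheets over $\Sigma$ we set
\[
f^1=2q_1-q_2-60,\qquad f^2=q_1-q_2-40,\qquad f^3=0 .
\]
Then $h$ is given on $O^{13}$, $O^{23}$ and $O^{12}$ by
\[
2q_1-q_2-60,\qquad q_1-q_2-40,\qquad q_1-20,
\]
respectively. The differentials are $2du-dv$, $du+dv$ and $du$, so \eqref{eq:signs} holds over $\Sigma$.

Over the loops we take $h=H(u)+\mu(u)v$, with $\mu=-1$ near the handles and $H'>|\mu'|$ everywhere. This is possible. Along the upper loop, $H$ must rise from $-52$ to $-44$, while $\mu$ goes from $-1$ to $1$. Along the lower loop, $H$ must rise from $-36$ to $-24$, while $\mu$ goes from $1$ to $-1$ and then to $0$. In both cases the increase of $H$ exceeds the total variation of $\mu$.

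Finally, extend $f$ arbitrarily along $T$ over both loops. Define it at the source points by the prescribed difference $h$, and extend it arbitrarily to the rest of $P^+$.
\end{proof}

\begin{remark}
The function $h$ has to increase along $O$, and yet its first value over the origin is the sum of its two later ones. This is possible because all three values are negative.
\end{remark}

\subsection{The filling}\label{sec:L}

Lemma~\ref{lem:smooth} in the appendix provides a smooth exact Lagrangian $L_P\subset T^*P^+$ that agrees with $C$ at infinity. It is arbitrarily close to $C$, except over small neighbourhoods of the cusps, where there is only one sheet.

Different sheets of $C+df$ stay a positive distance apart in $T^*\R^2$. This follows from Lemma~\ref{lem:f} on compact sets, and from the embeddedness of $\Lambda$ at infinity. We can therefore assume that $L_P+df$ is mapped injectively to $T^*\R^2$.

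Translation by $df$ is the time-one map of the Hamiltonian $\pm f$. To keep the end cylindrical, we cut off this Hamiltonian by $\rho(|p|/r)$. Here $p$ is the fibre coordinate, $\rho=1$ on $[0,1]$, and $\rho=0$ on $[2,\infty)$.

For large $r$, the new time-one map agrees with the translation on $\{|p|\leq r/2\}$. Elsewhere it changes base points and directions by $O(1/r)$. Since $\Lambda$ is embedded, no double points are created.

The image of $L_P$ is thus an embedded exact Lagrangian filling
\[
L\subset T^*Q\subset T^*\R^2\subset B^4
\]
of $\Lambda$, diffeomorphic to the interior of $P$. It retracts onto a part on which it is the graph of $df$. Hence its Maslov class vanishes, and we grade $L$ so that this part has degree zero. We choose the smoothing so small, and $r$ so large, that every face contains a point over which $L$ is just the union of the graphs of $df$ on the sheets.

\section{Sheaves with microsupport in $\Lambda$}

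For $\E\in\Loc(P)$ we write
\[
\Pi(\E)=\pi_!(F\otimes\E)\in\Sh(\R^2,\Lambda).
\]
Locally on $\R^2$, this is a direct sum with one term for each sheet.

\subsection{The sheaf of the filling}

\begin{proposition}\label{prop:Y}
Under the identification \eqref{eq:ident}, we have $Y_L\cong\Pi(k)$.
\end{proposition}

\begin{proof}
The stalk of $Y_L$ on a face is the Floer complex of $L$ with a cotangent fibre. By Section~\ref{sec:L}, it has one generator for each sheet over the face, all of degree zero. In particular, $Y_L$ is an ordinary sheaf supported on $\pi(P)$.

Let $\widetilde Q\to Q$ be the universal covering. By Lemma~\ref{lem:cover}, the components of $P\times_Q\widetilde Q$ are embedded half-open domains $P_j\subset\widetilde Q$. Let $F_j$ be their sheaves, and let $L_j\subset T^*\widetilde Q$ be the corresponding components of the preimage of $L$.

We claim that the pull-back of $Y_L$ to $\widetilde Q$ is a direct sum of sheaves $Y_j$. Take a small ball $U\subset\widetilde Q$, and identify it with its image in $Q$. By (W1), the restriction of $Y_L$ to $U$ is the module $K\mapsto CF(L^\epsilon,K)$, for Lagrangians $K\subset T^*U$. Sort the generators of these complexes according to the component $L_j$ on which they lie.

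The holomorphic polygons that define the module structure stay in the subsector $T^*Q$ \cite[Lemma 2.41]{GPS1}, so they lift to $T^*\widetilde Q$. The side of such a polygon on $L$ lifts to a single $L_j$. Hence the module splits. These splittings are compatible with restriction to smaller balls and with deck transformations, which proves the claim.

The sheaf $Y_j$ has stalk $k$ on the faces contained in $P_j$, and stalk zero on all other faces. Its microstalk along $\partial P_j$ is therefore non-zero. The total microstalk has rank one by (Y2), so the other summands have zero microstalk there.

It follows that the microsupport of each $Y_j$ at infinity is the lift of $\partial P_j$ alone. By Section~\ref{sec:domains}, $Y_j$ is the tensor product of $F_j$ with a local system of rank one. Since $k^\times=1$, there is a unique isomorphism $Y_j\cong F_j$. By uniqueness these isomorphisms commute with deck transformations, and so they descend to $Q$.
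\end{proof}

\begin{corollary}\label{cor:formal}
Every iterated extension of copies of $Y_L$ is isomorphic to $\Pi(\E)$ for some $\E\in\Loc(P)$.
\end{corollary}

\begin{proof}
Since $\pi$ is a local diffeomorphism, $F\otimes\E$ is naturally a direct summand of $\pi^*\Pi(\E)$. Restricting to the interior of $P$, we see that $\Pi$ is injective on all Ext groups.

By (Y3) and Proposition~\ref{prop:Y}, the injection $H^*(P)\to\Ext^*(\Pi(k),\Pi(k))$ is a map between spaces of the same finite dimension, and hence an isomorphism. Thus $\Pi$ is fully faithful on the triangulated subcategory generated by the trivial local system. The image of this subcategory is then closed under extensions.
\end{proof}

\subsection{A natural transformation}\label{sec:xi}

Fix a cross-section $\{u=\mathrm{const}\}$ of the upper loop, away from the handle and the cusps. Let $p_+$, $p_0$ and $p_-$ be its points with $v=2$, $v=1/2$ and $v=-2$. Both edges of $S$ are closed, so every $G\in\Sh(\R^2,\Lambda)$ has natural maps $G_{p_+}\leftarrow G_{p_0}\to G_{p_-}$. We define
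\[
\xi_G\colon\fib(G_{p_0}\to G_{p_+})\longrightarrow G_{p_0}\longrightarrow G_{p_-} .
\]

The domain of $\xi_G$ is the microstalk at the left edge of $S$. The face beyond the right edge of $T$ is unbounded, and $G$ vanishes there. So the codomain of $\xi_G$ is the microstalk at the right edge of $T$.

For $G=\Pi(\E)$, the domain is the summand belonging to $S$, and this summand maps to zero in $G_{p_-}$. Hence
\begin{equation}\label{eq:xi0}
\xi_{\Pi(\E)}=0 .
\end{equation}

\subsection{A wall that emits itself}\label{sec:wall}

Let $R_0=k[x,x^{1/2},x^{1/4},\dots]$. Let $R=R_0[t^{\pm1}]$ be the skew Laurent polynomial ring in which $t\,x^{a}\,t^{-1}=x^{a/2}$. Then \eqref{eq:main} holds in $R$.

\begin{proposition}\label{prop:M}
There is a sheaf $M\in\Sh(\R^2,\Lambda)$ of right $R$-modules, supported on $\pi(P)$, whose stalks are free of finite rank. For a left $R$-module $V$, the sheaf $M_V=M\otimes_RV$ has the following properties.
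\begin{enumerate}
\item If $V=k$, with all $x^a$, $a>0$, acting by $0$ and $t$ acting by $1$, then $M_k=\Pi(k)$.
\item The map $\xi_{M_V}$ is isomorphic to $x^2\colon V\to V$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take the local system on $Q$ with fibre $R$ which is trivialised away from one cross-cut of the upper loop, and whose transport across this cut is left multiplication by $t$. Let $\E$ be its pull-back to $P$. We cut the sheaf $\Pi(\E)$ along $\gamma$, and reglue it by automorphisms defined near $\gamma$.

Over $\Sigma$, the sheaf $\Pi(\E)$ is the sum of three terms $F^i\otimes R$, one for each sheet. Write $e_{ij}\colon F^i\to F^j$ for the map which is the identity wherever both stalks are non-zero. This is a morphism of sheaves in the following regions.
\begin{itemize}
\item $e_{23}$ is a morphism near the vertical axis, where both sheaves are constant.
\item $e_{13}$ is a morphism near the eastern half-axis, for the same reason.
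\item $e_{12}$ is a morphism near the whole horizontal axis, where it is restriction to the closed set $\{q_1\leq1\}$.
\end{itemize}

On the four half-axes we use the automorphisms
\[
w_{\mathrm W}=1+x\,e_{12},\qquad
w_{\mathrm N}=w_{\mathrm S}=1+x\,e_{23},\qquad
w_{\mathrm E}=1+x\,e_{12}+x^2e_{13},
\]
where the coefficients act by left multiplication. In characteristic two these are involutions, so the direction in which a half-axis is crossed does not matter. Near the origin we have $e_{23}\circ e_{12}=e_{13}$ and $e_{12}\circ e_{23}=0$. Therefore
\[
w_{\mathrm S}\,w_{\mathrm W}\,w_{\mathrm N}=w_{\mathrm E},
\]
which is the cocycle condition at the crossing.

Along each loop we use an automorphism $1+X$, where $X$ is a parallel map from the summand of $S$ to the summand of $T$. We check the matching conditions with \eqref{eq:table}.
\begin{itemize}
\item The lower loop starts with $w_{\mathrm S}$ and ends with $w_{\mathrm W}$. The transport is trivial, and $X=x$ at both ends.
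\item The upper loop starts with $w_{\mathrm E}$. Since $e_{12}=0$ for $q_1>1$, we have $X=x^2$ there. Parallel transport turns this into $t\,x^2\,t^{-1}=x$, which agrees with $w_{\mathrm N}$.
\end{itemize}

The reglued sheaf $M$ is locally isomorphic to $\Pi(\E)$, and so it has the same microsupport and the same stalks. The gluing maps commute with right multiplication by $R$. For $V=k$ the local system and the gluing maps become trivial, which gives (1). On the way from $p_0$ to $p_-$ we cross $\gamma$ once, so $\xi$ is given by $X$. This gives (2).
\end{proof}

\subsection{Semicontinuity}

Let $\K$ be the field of fractions of $R_0$. The skew Laurent polynomial ring $\K[t^{\pm1}]\supset R$ is a Noetherian domain, and so it has a skew field of fractions $\D$. By Proposition~\ref{prop:M},
\begin{equation}\label{eq:xi1}
\xi_{M_\D}\neq0 .
\end{equation}

\begin{lemma}\label{lem:rank}
For a matrix over $R$, the rank over $\D$ is at least the rank of its image under the homomorphism $R\to k$ given by $x^a\mapsto0$ for $a>0$ and $t\mapsto1$.
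\end{lemma}

\begin{proof}
It suffices to show that a square matrix $A$ which is invertible over $k$ is invertible over $\D$. Suppose not. Then $yA=0$ for some non-zero row vector $y$ over $\D$.

After clearing denominators on the left, we can write $y=\sum_jy_jt^j$, where the finitely many row vectors $y_j$ have entries in $R_0$. Multiplying on the left by a suitable $x^{-a}$, we can also assume that one of these entries has a non-zero constant term.

Now reduce modulo the two-sided ideal generated by the positive powers of $x$. We obtain a relation $\bar y\bar A=0$ over $k[t^{\pm1}]$, with $\bar y\neq0$. This is impossible, since $\det\bar A$ is non-zero at $t=1$.
\end{proof}

\begin{proposition}\label{prop:semi}
Let $K$ be a compact object of $\Sh(\R^2,\Lambda)$. If $\Hom(K,M_k)=0$, then $\Hom(K,M_\D)=0$.

The same holds for the pull-backs of $\Lambda$, $M_k$ and $M_\D$ to a finite covering of $Q$, and in the ungraded categories.
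\end{proposition}

\begin{proof}
The stalk functors on the faces are corepresented by compact objects, namely the cotangent fibres. They jointly detect the zero sheaf, so the fibres split-generate all compact objects. By \cite{Tho}, the object $K\oplus K[1]$ is a finite iterated cone of shifted fibres. We replace $K$ by this object.

The stalks of $M$ are free of finite rank. Hence $\Hom(K,M)$ is represented by a free right $R$-module of some finite rank $N$ with a differential $d$, and $\Hom(K,M_V)$ is its tensor product with $V$.

For $V=k$ or $V=\D$, the total homology has dimension $N-2\operatorname{rank}_V(d)$. By Lemma~\ref{lem:rank}, this number is no larger for $\D$ than for $k$. The argument applies without change to coverings and to the ungraded categories.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:link}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
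Suppose that the filling $L$ of Section~\ref{sec:L} is regular, and let $\Delta$ be given by Proposition~\ref{prop:regular}. Then $M_k\cong Y_L$ belongs to $\Delta^\perp$. By Proposition~\ref{prop:semi}, so does $M_\D$. We will show that $\xi$ vanishes on all of $\Delta^\perp$, which contradicts \eqref{eq:xi1}.

By (Y2), the equivalence $\Delta^\perp\simeq\Loc(L)$ takes $Y_L$ to a local system of rank one. After a shift, this is the trivial local system $k$.

The domain and codomain of $\xi$ are microstalk functors. On $\Delta^\perp$ they are therefore shifts of the stalk functor of $\Loc(L)$. Both take $Y_L$ to $k$ in degree zero, so there is no shift. By the Yoneda lemma, the restriction of $\xi$ to $\Delta^\perp$ is given by the action of an element
\[
\zeta\in H_0(\Omega L)=k[\pi_1L].
\]

Let $\pi_1L\to G$ be a homomorphism onto a finite $2$-group. The regular representation $k[G]$ is an iterated extension of trivial representations. It therefore corresponds to an iterated extension of copies of $Y_L$. By Corollary~\ref{cor:formal} and \eqref{eq:xi0}, the element $\zeta$ acts on it by zero. In other words, $\zeta$ maps to zero in $k[G]$.

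The group $\pi_1L$ is free, and hence residually a finite $2$-group. We can thus choose $G$ so that the finite support of $\zeta$ is mapped injectively. It follows that $\zeta=0$. This proves the theorem for $n=2$.

For $n\geq3$, embed $\R^2\times S^{n-2}$ in $\R^n$ as a tubular neighbourhood of the standard sphere. The product of $L$ with the zero-section of $T^*S^{n-2}$ is a filling of $\Lambda\times S^{n-2}$ in $T^*\R^n\subset B^{2n}$, with vanishing Maslov class.

Replace $P$, $Q$ and $\widetilde Q$ by their products with $S^{n-2}$, pull back all sheaves along the projection, and extend them by zero to $\R^n$. The proofs of Propositions~\ref{prop:Y}, \ref{prop:M} and \ref{prop:semi}, and of Corollary~\ref{cor:formal}, are unchanged. The group $\pi_1(L\times S^{n-2})$ is either free or the product of a free group with $\Z$. It is again residually a finite $2$-group, so the argument above applies.
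\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:link}]
Let $Q'\to Q$ be the finite covering of Lemma~\ref{lem:cover}. Let $P_1,\dots,P_m\subset Q'$ be the components of $P\times_QQ'$, with sheaves $F_j$ and Legendrian boundaries $\Lambda_j\subset S^*Q'$. Write $\Lambda'$ for the union of the $\Lambda_j$, and $M'_V$ for the pull-back of $M_V$. Then $M'_k=\bigoplus_jF_j$. The preimage of $L$ is a filling of $\Lambda'$ in $X_{Q'}$, whose components fill the sublinks $\Lambda_j$.

The domain $X_{Q'}$ is a four-ball with one-handles. Choose a Legendrian link $\Gamma\subset\partial X_{Q'}$ with one component for each one-handle, passing once over that handle and over no other. By general position we may assume that $\Gamma\subset S^*Q'\setminus\Lambda'$. Add a small zig-zag to the front of each component of $\Gamma$.

Weinstein two-handles attached along $\Gamma$ cancel the one-handles, so the result is the standard ball \cite[Chapter 12]{CE}. We now regard $\Lambda'$ as a link in its boundary. The filling extends cylindrically, which proves (1).

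A sheaf has zero microstalk along any component whose front has a zig-zag \cite[Proposition 5.8]{STZ}. By (W3), every module therefore vanishes on the new cocores. Lemma~\ref{lem:handles} and \eqref{eq:ident} give
\[
\Mod(B^4,\Lambda')=\Sh(Q',\Lambda').
\]
We use the ungraded version of this category from now on.

Suppose that $L_1\sqcup\dots\sqcup L_m$ is a regular filling with $\partial L_j=\Lambda_j$. Proposition~\ref{prop:regular} gives a finite set $\Delta$ of compact objects with
\begin{equation}\label{eq:product}
\Delta^\perp\simeq\Loc(L_1)\times\dots\times\Loc(L_m).
\end{equation}
The trivial local system on $L_j$ corresponds to a sheaf $N_j\in\Delta^\perp$. Its microstalk has rank one along $\Lambda_j$, and is zero along the rest of $\Lambda'$.

Each boundary component of $P_j$ covers $\partial P$, and so contains an arc facing the collar of $\partial Q'$. Thus each component of $Q'\setminus P_j$ meets this collar, and $N_j$ vanishes outside $P_j$. By Section~\ref{sec:domains}, $N_j$ is the tensor product of $F_j$ with a local system of rank one. This local system is trivial, since $P_j$ retracts onto a graph and $k^\times=1$.

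Hence $M'_k\in\Delta^\perp$. By Proposition~\ref{prop:semi}, we also have $M'_\D\in\Delta^\perp$.

Define $\xi$ using a lift to $Q'$ of the cross-section in Section~\ref{sec:xi}. Since each $P_j$ is embedded, the bands $S$ and $T$ over this lift belong to different components $P_i$ and $P_j$. So $\xi$ is a natural map from a microstalk on $\Lambda_i$ to a microstalk on $\Lambda_j$.

By \eqref{eq:product}, every object of $\Delta^\perp$ is a direct sum of objects on which one of these two microstalks vanishes. Thus $\xi=0$ on $\Delta^\perp$. This contradicts \eqref{eq:xi1}, and proves (2).
\end{proof}

\appendix
\section{}

The following smoothing lemma was used in Section~\ref{sec:L}. The notation is that of Section~\ref{sec:domains}.

\begin{lemma}\label{lem:smooth}
Let $N\subset P^+$ be a neighbourhood of the cusps, and let $\delta>0$. There is an exact Lagrangian filling $L_P\subset T^*P^+$ of $\Lambda_P$, diffeomorphic to the interior of $P$, which agrees with $C$ outside the union of $T^*N$ and the $\delta$-neighbourhood of $\partial P$ in $T^*P^+$.
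\end{lemma}

\begin{proof}
Along a smooth arc of $\partial P$, use collar coordinates. The set $C$ is then the product of the zero-section over the arc with the union of two half-axes in $T^*\R$. Replace the two half-axes by a smooth embedded curve which agrees with them outside a small disc, and which encloses zero signed area with them. This smooths $C$ away from the cusps, with a primitive that vanishes wherever $C$ is unchanged.

Near a cusp, let $(\sigma,\tau)$ be the fibre coordinates dual to $(s,z)$, and assume that the coorientation is $dz$. Choose a smooth function $\chi\colon(0,\infty)\to[0,\infty)$ such that
\begin{itemize}
\item $\chi=0$ on $[1,\infty)$ and $\chi'<0$ on $(0,1)$,
\item $\chi(\tau)\to\infty$ as $\tau\to0$, and
\item $\tau\chi'(\tau)$ is bounded.
\end{itemize}
For $w\in\R$ and $\tau>0$, set
\[
s=w^2+\chi(\tau),\qquad z=2w^3-3w\tau\chi'(\tau),\qquad\sigma=-3w\tau .
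\]
This surface is a graph over the $(\sigma,\tau)$-half-plane, and for $\tau\geq1$ it is the cone over $\Lambda_P$. On it we have
\[
\sigma\,ds+\tau\,dz=d\bigl(-3w\tau^2\chi'(\tau)\bigr),
\]
so it is exact Lagrangian, with a primitive that vanishes at infinity. For small $s_0>0$, its part with $s\leq2s_0$ lies over $N$.

It remains to join the two models over $s_0\leq s\leq2s_0$. In each model, the slice at a fixed $s>0$ projects to an embedded arc in the $(z,\tau)$-plane. For the cusp model this holds because $z$ has the sign of $w$. In both cases the arc agrees at infinity with the two half-lines $z=\pm2s^{3/2}$, $\tau>0$, and the integral of $\tau\,dz$ along it is zero.

Choose a smooth family of embedded arcs with these two properties, lying over $N$, which agrees with the cusp model near $s_0$ and with the collar model near $2s_0$. Let $g_s$ be the compactly supported primitive of $\tau\,dz$ on the arc with parameter $s$. Setting $\sigma=\partial_sg_s-\tau\,\partial_sz$ turns the family into an embedded exact Lagrangian. It is the cone over $\Lambda_P$ at infinity, and it joins the two models.
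\end{proof}

\end{document}
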